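\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3.3cm,vmargin=3.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\rd}{\mathrm d}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Real}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\title{An Oka principle for compact Riemann surface laminations}
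\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Let $M$ be a compact metrisable space laminated by Riemann surfaces, whose transversals have covering dimension at most $d<\infty$. A map out of $M$ is \emph{holomorphic} if it is continuous, and holomorphic on each leaf. The \emph{degree} of $f\colon M\to\bP^m$ is the \v Cech class $c_1(f^*\cO(1))\in H^2(M;\bZ)$.

Write $K$ for the cotangent bundle of the leaves. We call a holomorphic line bundle $L$ \emph{large} if $L\otimes K^{-1}$ has a metric of positive curvature along the leaves. We call a class $\alpha\in H^2(M;\bZ)$ \emph{large} if $\alpha-c_1(K)$ is positive on every foliation cycle, that is, on every non-zero invariant transverse measure. On a compact Riemann surface of genus $g$, both conditions say that the degree exceeds $2g-2$. For a large class we put
\[
e(\alpha)=\inf\big\{\deg(\alpha|_\Lambda)-2g(\Lambda)+2 \ \big|\ \Lambda\text{ a compact leaf}\big\}\in\{1,2,\dotsc,\infty\}.
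\]
Let $\Map_\alpha(M,\bP^m)$ be the space of continuous maps of degree $\alpha$, with the uniform topology. Let $\Hol^+_\alpha(M,\bP^m)$ be the subspace of those holomorphic $f$ for which $f^*\cO(1)$ is large. Our main result is:

\begin{maintheorem}\label{thm:main}
Let $m\geq 2$ and let $\alpha$ be large. If $M$ has no compact leaf, then the inclusion
\[
\Hol^+_\alpha(M,\bP^m)\hookrightarrow\Map_\alpha(M,\bP^m)
\]
is a weak homotopy equivalence. In general, it is $j$-connected for every $j<2(e(\alpha)-1)-d$.
\end{maintheorem}

Thus, in the absence of compact leaves, the Oka principle holds on the compact space $M$ in a fixed degree, with no stabilisation. We assume nothing about holonomy or vanishing cycles, and no transverse regularity beyond continuity. Here are some special cases.
\begin{enumerate}
\item Suppose that $K$ is trivial and that no leaf is compact. Then $f^*\cO(1)$ is large exactly when $f$ is non-constant on every leaf (Example~\ref{ex:flat}). The space of all such holomorphic maps is therefore weakly equivalent to the space of continuous maps whose degree is positive on every foliation cycle.
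\item In particular, let $M=\bR^n/\bZ^n$, with $n\geq3$, be foliated by the translates of a dense plane, identified with $\bC$. Holomorphic maps are then quasi-periodic entire curves. If $n\leq 2m$ and $\alpha$ is positive on the plane, those of degree $\alpha$ form a non-empty path-connected space, however small the pairing is.
\item If $M$ has no invariant transverse measure, then no leaf is compact and every class is large. So every continuous map $M\to\bP^m$ is homotopic to a holomorphic one.
\item If $M$ is a compact Riemann surface of genus $g$ and $\alpha\geq 2g$, then $\Hol^+_\alpha$ consists of all holomorphic maps of degree $\alpha$, and the inclusion is $(2\alpha-4g+1)$-connected.
\end{enumerate}
The superscript $+$ cannot be dropped in general, see Example~\ref{ex:constants}.

\subsection{Relations to previous work}

Holomorphic and continuous maps to $\bP^m$ have classically been compared in two settings. On a Stein manifold the two spaces are weakly equivalent, by the Oka principle of Grauert and Gromov \cite{Gro89}. On a compact Riemann surface, Segal \cite{Seg79} showed that they have the same homology in a range growing with the degree. His theorem was extended to maps out of projective spaces by Mostovoy \cite{Mos06}, and out of smooth projective varieties by Aumonier \cite{Aum24}. A compact lamination without compact leaves belongs to neither setting. Each leaf is Stein, yet all holomorphic functions on $M$ are constant as soon as every leaf is dense.

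Holomorphic maps from laminations to projective spaces have been constructed by Ghys \cite{Ghy99}, Gromov \cite{Gro99} and Deroin \cite{Der08} using Poincar\'e series. They have also been obtained from the $\dbar$-equation by Ohsawa and Sibony \cite{OS00} and by Forn\ae ss and Wold \cite{FW11}. These constructions pass to a power of a positive line bundle, and do not prescribe the homotopy class of the map. For taut foliations of $3$-manifolds, Calegari \cite{Cal20} constructs leafwise branched covers of the sphere by topological means, and discusses which Euler classes occur. We know of no earlier description of the homotopy type of the space of holomorphic maps for a general lamination.

\subsection{Open questions}

We do not treat the target $\bP^1$. Our argument needs the common zeros of $m$ general sections to be finite on each leaf, which fails for $m=1$. We do not know whether the first assertion of Theorem~\ref{thm:main} holds in that case.

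When there are compact leaves our range has slope $2$, whereas Segal's has slope $2m-1$, and we do not expect it to be optimal. One may also ask for a version with higher-dimensional leaves. The maximum principle behind Proposition~\ref{prop:dbar} is special to complex dimension one.

\subsection{Proof strategy}

As in \cite{Aum24}, we regard a map as a tuple $(s_0,\dotsc,s_m)$ of sections without common zero of a line bundle $L$ whose holomorphic structure may vary, and the range is governed by the number of points at which $L$ interpolates. A family of maps parametrised by a ball $B$ is a single map out of the lamination $M\times B$. So it is enough to deform one tuple of continuous sections to a holomorphic tuple.

We do this one coordinate at a time, by the method of removal of singularities of Gromov and Eliashberg \cite{GE71}. The section $s_i$ may be replaced by any section which is close to it on the common zero set $Z$ of the others. The set $Z$ can have high dimension. However, after a perturbation it meets each leaf in finitely many points, and we show that holomorphic sections are dense on such a set. By duality, the obstruction to density is an integrable meromorphic section of a negative line bundle on a single leaf, with finitely many poles. A non-compact leaf carries no such section other than zero.

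\subsection{Outline}

Section~\ref{sec:bundles} fixes conventions and collects facts about positivity and measures. In Section~\ref{sec:interpolation} we solve the $\dbar$-equation and prove two interpolation results. Section~\ref{sec:proof} contains the proof of Theorem~\ref{thm:main}.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Line bundles and measures on a lamination}\label{sec:bundles}

Most of this section is standard, see \cite{Can93,Ghy99}.

A \emph{chart} is an open subset of $M$ identified with $D\times T$, where $D\subset\bC$ is the unit disc. Changes of chart have locally the form $(z,t)\mapsto(z'(z,t),t'(t))$, with $z'$ holomorphic in $z$. We always take charts to be relatively compact in bigger charts on which the bundles at hand are trivial. Finitely many half-size charts $\frac12D\times T$ cover $M$.

Given two charts, the pairs $(t,t')$ whose plaques lie on the same leaf form a countable union of graphs of \emph{holonomy maps}, which are homeomorphisms between open subsets of the transversals. In particular, the relation of lying on the same leaf is $\sigma$-compact. A subset of $M$ is \emph{saturated} if it is a union of leaves.

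A function or section is \emph{smooth} if all its derivatives along the leaves exist and are continuous on $M$. Holomorphic sections are smooth, smooth partitions of unity exist, and smooth sections are dense among continuous ones. All forms and differential operators are taken along the leaves. We write $\|\cdot\|$ for the supremum norm and $H^0(L)$ for the Banach space of holomorphic sections of $L$. We fix a smooth conformal metric, with area form $\vol$ and Laplacian $\Delta$, so that $\Delta\psi\cdot\vol=2i\partial\dbar\psi$. The leaves are complete for this metric.

Every topological line bundle has a smooth structure, unique up to isomorphism, and admits a $\dbar$-operator. Every such operator defines a holomorphic structure, because the Cauchy transform provides local holomorphic frames depending continuously on $t$. The \emph{curvature} of a Hermitian holomorphic line bundle is the function $\kappa=-\Delta\log|\xi|$, where $\xi$ is a local holomorphic frame. Its integral over a compact leaf is $2\pi$ times the degree. The bundle is \emph{positive} if $\kappa>0$ for some metric. If we add a $(0,1)$-form $a$ to the $\dbar$-operator and multiply the norm by $\exp(-\psi)$, the curvature becomes
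\begin{equation}\label{eq:curvature}
\kappa+\Delta\psi+\frac{\rd\Real(2ia)}{\vol}.
\end{equation}
Note that every real $1$-form can be written as $\Real(2ia)$.

\begin{definition}
A probability measure $\nu$ on $M$ is \emph{harmonic} if $\int\Delta\psi\,\rd\nu=0$ for every smooth function $\psi$. It is a \emph{foliation cycle} if $\int(\rd b/\vol)\,\rd\nu=0$ for every smooth $1$-form $b$.
\end{definition}

These notions are due to Garnett \cite{Gar83} and Sullivan \cite{Sul76}, who identified foliation cycles with normalised invariant transverse measures. By \eqref{eq:curvature}, the integral of $\kappa/2\pi$ against a foliation cycle depends only on the Chern class. This is the pairing used in the introduction. The following use of the Hahn--Banach theorem goes back to Sullivan.

\begin{lemma}\label{lem:HB}
\leavevmode
\begin{enumerate}
\item If a continuous function $\varphi$ has positive integral against every harmonic measure, then $\varphi+\Delta\psi>0$ for some smooth $\psi$.
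\item A class is large if and only if it is the Chern class of a large line bundle.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $V$ be a linear space of continuous real functions. If $\varphi+V$ misses the open cone of strictly positive functions, a separating functional gives a probability measure $\nu$ which annihilates $V$ and has $\int\varphi\,\rd\nu\leq0$. Taking for $V$ the space of Laplacians gives (1). Taking the space of functions $\rd b/\vol$ and using \eqref{eq:curvature} shows that a large class comes from a large bundle. The converse is immediate.
\end{proof}

By a \emph{measure on} a line bundle we mean a bounded linear functional on its continuous sections. Equations between measures can be restricted to leaves:

\begin{lemma}\label{lem:restrict}
Let $P$ be a differential operator with smooth coefficients between two line bundles. Let $\Xi$ and $\mu$ be measures such that $\Xi(P\sigma)=\mu(\sigma)$ for every smooth $\sigma$. Then the same equation holds for the restrictions of $\Xi$ and $\mu$ to any saturated Borel set. For their restrictions to a leaf, it holds in the sense of distributions on that leaf.
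\end{lemma}

\begin{proof}
We may assume that $\sigma$ is supported in a chart $D\times T$. Since $P$ commutes with multiplication by continuous functions of $t$, the scalar measures $(P\sigma)\,\Xi$ and $\sigma\mu$ have the same pushforward to $T$. For the first claim, evaluate this pushforward on the trace of the saturated set. For the second, evaluate it on a point of $T$, and note that every test section on a plaque extends to a smooth section supported in the chart.
\end{proof}

The next lemma is where the non-compactness of a leaf is used.

\begin{lemma}\label{lem:liouville}
Let $\Lambda$ be a non-compact leaf.
\begin{enumerate}
\item Every harmonic measure gives mass zero to $\Lambda$.
\item Let $F$ be a positive line bundle on $M$. Every integrable meromorphic section $\omega$ of $F^{-1}|_\Lambda$ with finitely many poles is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
The plaques of a finite atlas have bounded diameter and area bounded below, so $\Lambda$ has infinite area. The mean value inequality holds on them with a uniform constant. Hence an integrable harmonic function on $\Lambda$ tends to zero at infinity, and so does $|\omega|$.

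By Lemma~\ref{lem:restrict} and Weyl's lemma, the restriction of a harmonic measure to $\Lambda$ has an integrable harmonic density. This density vanishes by the maximum principle, which proves (1).

For (2), give $F$ a metric of curvature $\kappa\geq c>0$. Suppose that $\omega\neq0$ has $p$ poles, counted with multiplicity. If $-R$ is a regular value of $u=\log|\omega|$, then $\Omega_R=\{u>-R\}$ is relatively compact with smooth boundary. It contains all the poles and none of the zeros. Away from zeros and poles we have $\Delta u=\kappa$, so Green's formula gives
\[
\int_{\Omega_R}\kappa\,\vol-2\pi p=\int_{\partial\Omega_R}\partial_nu\leq0,
\]
where $n$ is the outer normal. Thus $\Omega_R$ has area at most $2\pi p/c$. Letting $R\to\infty$ shows that $\Lambda$ has finite area, a contradiction.
\end{proof}

We end with two examples which illustrate the definition of $\Hol^+$. Both use that the trivial bundle on a compact lamination is never positive, since $\kappa\leq0$ where a global frame has minimal norm.

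\begin{example}\label{ex:flat}
Suppose that $K$ is holomorphically trivial, and let $f\colon M\to\bP^m$ be holomorphic. If $f$ is constant on a leaf, then $f^*\cO(1)$ is trivial on the closure of that leaf, so it is not large. If $f$ is non-constant on every leaf, then the pullback of the Fubini--Study metric has curvature $\kappa\geq0$, with isolated zeros on each plaque. Harmonic measures disintegrate into absolutely continuous measures on plaques \cite{Gar83,Can03}, so $\kappa$ has positive integral against each of them. By Lemma~\ref{lem:HB}, the bundle $f^*\cO(1)$ is large.
\end{example}

\begin{example}\label{ex:constants}
Let $M$ be the weak stable foliation of the geodesic flow of a closed hyperbolic surface. Every leaf is dense, $K$ is positive, and there is no foliation cycle. A holomorphic map close to a constant lands in an affine chart, so it is constant by the maximum principle. The constants therefore form a component of the space of holomorphic maps, and they do not lie in $\Hol^+_0$. Theorem~\ref{thm:main} provides a second component consisting of null-homotopic maps. Hence the inclusion of all holomorphic maps of degree $0$ into $\Map_0$ is not injective on $\pi_0$.
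\end{example}

\section{Interpolation on sparse sets}\label{sec:interpolation}

In this section $L=K\otimes F$ is a large line bundle, and $e(L)=e(c_1(L))$. Thus $F$ is positive, and has degree at least $e(L)$ on each compact leaf.

A section of $L$ is an $F$-valued $(1,0)$-form, and its $\dbar$ can be written as $g\,\vol$ for a section $g$ of $F$. Given a metric on $F$ of curvature $\kappa$, let $\nabla$ be the Chern connection and $\partial$ its $(1,0)$-part. The Bochner--Kodaira identity for a section $v$ of $F$ reads
\[
2i\,\dbar\partial v=(\nabla^*\nabla v+\kappa v)\,\vol .
\]
For high powers of a positive bundle on a hyperbolic lamination, continuous solutions of the $\dbar$-equation were obtained in \cite{FW11}. We need them for $L$ itself.

\begin{proposition}\label{prop:dbar}
Fix a metric on $F$ with $\kappa>0$. For every smooth section $g$ of $F$ there is a smooth section $v$ with
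\[
\nabla^*\nabla v+\kappa v=g\qquad\text{and}\qquad\|v\|\leq\|g/\kappa\|.
\]
The section $u=2i\,\partial v$ of $L$ satisfies $\dbar u=g\,\vol$ and $\|u\|\leq C\|g\|$, with $C$ independent of $g$.
\end{proposition}

\begin{proof}
A solution on an open subset of a leaf satisfies
\begin{equation}\label{eq:subharmonic}
\tfrac12\Delta|v|^2\geq\kappa|v|^2-|g||v|,
\end{equation}
so $|v|\leq|g|/\kappa$ at an interior maximum of $|v|$. On a compact leaf, the positive operator $\nabla^*\nabla+\kappa$ is invertible. On a non-compact leaf, we solve the equation with zero boundary values on an exhaustion by smooth domains, and extract a limit using interior elliptic estimates. Making a choice on each leaf gives a solution $v$ with the stated bound.

We now show that $v$ is continuous on $M$. Using local unitary frames, put
\[
\osc(x)=\limsup_{y\to x}|v(y)-v(x)|,\qquad \delta=\sup_{x\in M}\osc(x)<\infty.
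\]
Fix finitely many half-size charts covering $M$. Let $x=(z,t)$ lie in one of them, and let $(z_n,t_n)\to x$ be a sequence realising $\osc(x)$. By interior estimates, a subsequence of $v(\cdot,t_n)$ converges with all derivatives on compact subsets of $D$. Its limit $w$ solves the same equation as $v(\cdot,t)$.

The function $\varphi=|w-v(\cdot,t)|^2$ is at most $\delta^2$ on $D$. By \eqref{eq:subharmonic} with $g=0$, it satisfies $\Delta_0\varphi\geq c\varphi$, where $\Delta_0$ is the Euclidean Laplacian and $c>0$ is independent of $x$. Choose $\eta>0$ with $4\eta\leq c(1-\eta)$. The function $b(\zeta)=1-\eta(1-|\zeta|^2)$ satisfies $\Delta_0b\leq cb$ and equals $1$ on $\partial D$. So $\varphi\leq\delta^2b$ by the maximum principle, and
\[
\osc(x)^2=\varphi(z)\leq(1-3\eta/4)\,\delta^2 .
\]
Hence $\delta=0$.

All leafwise derivatives of $v$ are uniformly bounded by interior estimates, so they too are continuous. The bound on $u$ follows from the interior gradient estimate $\|\nabla v\|\leq C(\|v\|+\|g\|)$.
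\end{proof}

Our first interpolation result is approximate. It allows the points of the set to collide as the leaf varies.

\begin{proposition}\label{prop:density}
Let $Z\subset M$ be a compact set meeting each leaf in a finite set of cardinality less than $e(L)$. Then every continuous section of $L$ over $Z$ is a uniform limit of restrictions of elements of $H^0(L)$.
\end{proposition}

\begin{proof}
Let $\mu$ be a measure on $L$ which is supported in $Z$ and annihilates $H^0(L)$. By the Hahn--Banach theorem, it suffices to show that $\mu=0$.

For a smooth section $g$ of $F$, set $\Xi(g)=\mu(u)$, where $u$ is any smooth solution of $\dbar u=g\,\vol$. This does not depend on $u$. By Proposition~\ref{prop:dbar} it extends to a measure $\Xi$ on $F$, and by construction
\begin{equation}\label{eq:dual}
\Xi(\dbar\sigma/\vol)=\mu(\sigma)\qquad\text{for every smooth section $\sigma$ of $L$.}
\end{equation}

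Let $Z^*$ be the union of the leaves meeting $Z$, which is $\sigma$-compact. Fix a Borel linear order on $M$, and let $\pi\colon Z^*\to Z$ send a point to the least point of $Z$ on its leaf. This map is Borel by the Lusin--Novikov theorem, according to which a Borel relation with countable sections is a countable union of graphs of partial Borel maps \cite[Theorem~18.10]{Kec95}. The non-empty fibres of $\pi$ are leaves.

Disintegrate the restriction of $|\Xi|+|\mu|$ to $Z^*$ over its pushforward $\bar\nu$ under $\pi$. We obtain finite measures $\Xi_y$ and $\mu_y$, carried by the leaf $\Lambda_y$ through $y$ and by $Z\cap\Lambda_y$ respectively, such that
\[
\Xi|_{\pi^{-1}(E)}=\int_E\Xi_y\,\rd\bar\nu(y),\qquad\mu|_{\pi^{-1}(E)}=\int_E\mu_y\,\rd\bar\nu(y)
\]
for every Borel set $E\subset Z$. Apply Lemma~\ref{lem:restrict} to the saturated sets $\pi^{-1}(E)$. It shows that, for each $\sigma$, the pair $(\Xi_y,\mu_y)$ satisfies \eqref{eq:dual} for almost every $y$. Smooth sections are separable in the leafwise $C^1$ norm, so for almost every $y$ this holds for all $\sigma$ at once.

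Fix such a $y$. By Lemma~\ref{lem:restrict} again, $\Xi_y$ is a distributional section of $F^{-1}$ on $\Lambda_y$ whose $\dbar$ is, up to sign, the finite sum of Dirac masses $\mu_y$. Subtracting Cauchy kernels locally and applying Weyl's lemma, we find that $\Xi_y=\omega\,\vol$. Here $\omega$ is a meromorphic section of $F^{-1}$ whose poles are simple and lie in $Z\cap\Lambda_y$. It is integrable because $\Xi_y$ is finite.

If $\Lambda_y$ is non-compact, then $\omega=0$ by Lemma~\ref{lem:liouville}. If $\Lambda_y$ is compact, then $\omega=0$ because it has fewer than $\deg(F|_{\Lambda_y})$ poles. So $\mu_y=0$ for almost every $y$, and $\mu=0$.
\end{proof}

For general position arguments we need to realise small data by small sections. This calls for exact interpolation, which we prove on simpler sets.

\begin{definition}
A \emph{slice} is a compact subset of a chart which meets each plaque of that chart at most once.
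\end{definition}

A slice is the graph of a continuous function on a compact subset of the transversal, so it has dimension at most $d$. The next proof uses weights with regularised logarithmic poles, a device familiar from interpolation in spaces of entire functions, see e.g.\ \cite{BO95}.

\begin{proposition}\label{prop:exact}
Let $k<e(L)$, let $x_1,\dotsc,x_k$ be distinct points of a leaf $\Lambda$, and let $Y_i$ be a slice containing $x_i$. There are pairwise disjoint compact neighbourhoods $Y_i'$ of $x_i$ in $Y_i$ such that every continuous section of $L$ over $Y'=\bigcup_iY_i'$ extends to an element of $H^0(L)$.
\end{proposition}

\begin{proof}
Extend the function defining $Y_i$ by Tietze's theorem, subtract it from the leaf coordinate, and rescale. This gives pairwise disjoint charts $D\times T_i$ in which $x_i=(0,t_i)$ and $Y_i$ lies in $\{z=0\}$.

Let $U$ be the convolution of $\log|z|$ with a smooth radial probability density supported in $\frac12D$. Then $U$ is smooth and equals $\log|z|$ for $|z|\geq\frac12$. Viewed in any of our charts, $\Delta U$ is non-negative and has integral $2\pi$ over each plaque. Fix $\lambda>1$ with $\lambda k<e(L)$.

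\emph{Step 1: choice of a metric.} We claim that there are compactly supported continuous functions $\tau_i\colon T_i\to[0,1]$, equal to $1$ near $t_i$, and a metric on $F$ whose curvature satisfies
\begin{equation}\label{eq:room}
\kappa-\lambda\sum_i\tau_i\,\Delta U>0 .
\end{equation}
The $i$-th term is computed in the $i$-th chart and extended by zero.

Start with any metric with $\kappa>0$, and take cutoff functions $\tau_i^n$ decreasing to the indicator function of $t_i$. If the claim fails, Lemma~\ref{lem:HB} gives harmonic measures $\nu_n$ such that
\[
\int\kappa\,\rd\nu_n\leq\lambda\sum_i\int\tau_i^{l}\,\Delta U\,\rd\nu_n\qquad\text{for all }l\leq n.
\]
Let $\nu$ be a weak limit of a subsequence, which is again harmonic. Letting $n\to\infty$ and then $l\to\infty$, we get
\[
\int\kappa\,\rd\nu\leq\lambda\sum_i\int_{D\times\{t_i\}}\Delta U\,\rd\nu .
\]
We have $\nu|_\Lambda=c\,\vol$ for a constant $c\geq0$. Indeed, if $\Lambda$ is compact then $\nu|_\Lambda$ has a harmonic density by Lemma~\ref{lem:restrict}, and otherwise $c=0$ by Lemma~\ref{lem:liouville}. So the right-hand side equals $2\pi\lambda kc$. The left-hand side is positive, hence $c>0$ and $\Lambda$ is compact. But then the left-hand side is at least $2\pi c\deg(F|_\Lambda)>2\pi\lambda kc$. This contradiction proves the claim.

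We fix this metric $|\cdot|$ and put $Y_i'=Y_i\cap(\{0\}\times\{\tau_i=1\})$.

\emph{Step 2: concentrating the curvature.} For $0<\rho<\frac12$, define
\[
\psi_\rho=\lambda\sum_i\tau_i(t)\big(U(z/\rho)+\log\rho-U(z)\big).
\]
The bracket vanishes for $|z|\geq\frac12$, so $\psi_\rho$ is smooth on $M$. Since $U(z/\rho)$ is subharmonic, \eqref{eq:room} shows that the curvature of $|\cdot|_\rho=\exp(-\psi_\rho)|\cdot|$ has a positive lower bound independent of $\rho$. Below, $C$ denotes constants independent of $\rho$ and of the data.

Let $\gamma$ be a continuous section of $L$ over $Y'$. Write it in holomorphic frames $\xi_i$ on the charts. Extend the coefficients to compactly supported continuous functions $\gamma_i$ on $T_i$, without increasing their norms. Put $\sigma=\sum_i\chi(z)\gamma_i(t)\xi_i$, where $\chi$ is a fixed test function on $D$ equal to $1$ on $\frac12D$. Then $\sigma=\gamma$ on $Y'$. Moreover $\dbar\sigma=g\,\vol$, where $\|g\|\leq C\|\gamma\|$ and $\psi_\rho=0$ on the support of $g$.

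Apply Proposition~\ref{prop:dbar} to $g$ with the metric $|\cdot|_\rho$. We obtain $v$ and $u$, with $|v|_\rho\leq C\|\gamma\|$ everywhere. The section $h=\sigma-u$ is holomorphic.

\emph{Step 3: the error on $Y'$.} Let $(0,t)\in Y_i'$. On the disc $|z|<\rho$ of its plaque, we have $\psi_\rho=\lambda\log\rho+O(1)$. Hence $|v|\leq C\rho^\lambda\|\gamma\|$ there. Write $v=f\xi$ in a fixed holomorphic frame of $F$, and let $|\xi|_\rho=\exp(-\phi)$. As $g$ vanishes on this disc, in the variable $\zeta=z/\rho$ we have
\[
u=2i\,(f_\zeta-2\phi_\zeta f)\,\rd\zeta\otimes\xi,\qquad\partial_{\bar\zeta}(f_\zeta-2\phi_\zeta f)=0 .
\]
The function $\phi-\lambda\log\rho$ and each of its derivatives in $\zeta,\bar\zeta$ are bounded on $|\zeta|<1$, uniformly in $\rho$ and $t$. The interior gradient estimate therefore bounds $f_\zeta-2\phi_\zeta f$ at the origin by $C\rho^\lambda\|\gamma\|$. Since $\rd\zeta=\rd z/\rho$, this gives
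\[
|u(0,t)|\leq C\rho^{\lambda-1}\|\gamma\|.
\]

Now fix $\rho$ with $C\rho^{\lambda-1}\leq\frac12$. For every $\gamma$ we have found $h\in H^0(L)$ with $\|\gamma-h|_{Y'}\|\leq\frac12\|\gamma\|$, and with $\|h\|$ at most a fixed multiple of $\|\gamma\|$. Repeating the construction on the error and summing the resulting series gives an exact extension.
\end{proof}

\section{Proof of \texorpdfstring{Theorem~\ref{thm:main}}{Theorem A}}\label{sec:proof}

\subsection{A comparison theorem for sections}

We first state a version of the main theorem for a fixed line bundle.

\begin{theorem}\label{thm:sections}
Let $m\geq2$, let $L$ be a large line bundle with $d<2(e(L)-1)$, and let $A\subset M$ be closed and saturated. Let $(s_0,\dotsc,s_m)$ be continuous sections of $L$ which have no common zero and are holomorphic on $A$. Then this tuple is homotopic, through tuples with the same two properties, to one which is holomorphic on $M$.
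\end{theorem}

The proof is given in Section~\ref{subsec:removal}. Before that, we deduce Theorem~\ref{thm:main}.

\subsection{From sections to maps}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $B$ be a closed ball of dimension $j<2(e(\alpha)-1)-d$. It suffices to show that every map of pairs
\[
\Phi\colon(B,\partial B)\longrightarrow\big(\Map_\alpha(M,\bP^m),\Hol^+_\alpha(M,\bP^m)\big)
\]
is homotopic, as a map of pairs, to one with image in $\Hol^+_\alpha$. When there is no compact leaf, this applies to every $j$.

After reparametrising, we may assume that $\Phi_b\in\Hol_\alpha^+$ for all $b$ in a collar of $\partial B$. The space $N=M\times B$ is laminated by the surfaces $\Lambda\times\{b\}$, with transversals of dimension at most $d+j$. We regard $\Phi$ as a map $N\to\bP^m$. The topological line bundle $L=\Phi^*\cO(1)$ comes with sections $s_0,\dotsc,s_m$ without common zero. Over the collar it has a holomorphic structure $\dbar_\Phi$ for which they are holomorphic. We shall give $L$ a large holomorphic structure on $N$ which agrees with $\dbar_\Phi$ on $A=M\times\partial B$.

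Let $\kappa_K$ be the curvature of $K$. By Lemma~\ref{lem:HB} there is a Hermitian holomorphic line bundle $L_0$ on $M$ of class $\alpha$ whose curvature exceeds $\kappa_K$. As $B$ is contractible, $L$ is topologically isomorphic to the pullback of $L_0$. By approximation we can make the isomorphism smooth over a smaller collar, and we use it to identify the two bundles.

Consider pairs consisting of a $\dbar$-operator and a metric on $L$ whose curvature exceeds $\kappa_K$. Over the interior of $B$, the pullback from $L_0$ is such a pair. For $b\in\partial B$, the bundle $\Phi_b^*\cO(1)$ is large. So there is a smooth function $\psi$ on $M$ such that $\exp(-\psi)$ times the pulled-back Fubini--Study norm has curvature greater than $\kappa_K$ on $M\times\{b\}$. This remains true for nearby parameters, by the Cauchy estimates. We thus get a pair with operator $\dbar_\Phi$ over a neighbourhood of $b$.

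Combine these pairs using a partition of unity on $B$, averaging the operators and the logarithms of the norms. The expression \eqref{eq:curvature} is affine in $(a,\psi)$, and functions on $B$ are constant on leaves. Hence the resulting curvature still exceeds $\kappa_K$. This is the required structure, and $e(L)=e(\alpha)$.

Now apply Theorem~\ref{thm:sections} to $N$, $L$ and $A$, and projectivise the homotopy of tuples. Whenever a tuple is holomorphic on $M\times\{b\}$, it defines a holomorphic map which pulls $\cO(1)$ back to the large bundle $L|_{M\times\{b\}}$. So the homotopy keeps $\partial B$ inside $\Hol^+_\alpha$, and ends with all of $B$ inside $\Hol^+_\alpha$.
\end{proof}

\subsection{General position}

From now on $L$ is as in Theorem~\ref{thm:sections}. We fix an integer $k$ such that
\[
d<2k\qquad\text{and}\qquad k<e(L).
\]
Sard's theorem is not available in the transverse direction, so we use dimension theory instead.

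\begin{lemma}\label{lem:dimension}
Let $S$ be a compact metrisable space of dimension less than $2k$, and let $r\geq0$. Any continuous maps $f_1,\dotsc,f_k\colon[0,1]^r\times S\to\bR^{r+2}$ can be uniformly approximated by continuous maps $f_1',\dotsc,f_k'$ such that, for each $t\in S$, at least one of the maps $f_i'(\cdot,t)$ has no zero.
\end{lemma}

\begin{proof}
By Ostrand's theorem \cite{Ost65}, the space $S$ has arbitrarily fine finite open covers which are unions of $2k$ families of pairwise disjoint sets. Group these families in pairs to obtain $\cU_1,\dotsc,\cU_k$. The nerve $P_i$ of $\cU_i$ has dimension at most one. Choose closed sets $S_i\subset\bigcup\cU_i$ covering $S$, a partition of unity $(\varphi_V)_{V\in\cU_i}$ on $S_i$, and points $t_V\in V$.

On $[0,1]^r\times S_i$, the map $f_i$ is close to $\sum_V\varphi_V(t)f_i(\cdot,t_V)$. The latter factors through the polyhedron $[0,1]^r\times P_i$, of dimension at most $r+1$. It can therefore be approximated by a map which misses $0\in\bR^{r+2}$. Extend the total correction to $[0,1]^r\times S$ by Tietze's theorem, keeping it small.
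\end{proof}

\begin{lemma}\label{lem:slices}
Let $Y$ be a countable union of slices, and let $s$ be a continuous section of $L$. There are arbitrarily small $h\in H^0(L)$ such that $s+h$ has fewer than $k$ zeros in $Y\cap\Lambda$ for every leaf $\Lambda$.
\end{lemma}

\begin{proof}
Consider the set of $k$-tuples of distinct points of $Y$ lying on a common leaf. Specify a slice for each entry, and a holonomy map relating the first entry to each of the others. This exhibits the set as a countable union of compact sets $S$, on each of which every coordinate projection $p_i$ is an embedding into a slice. In particular $\dim S\leq d$.

By Proposition~\ref{prop:exact} we can cover each $S$ by finitely many smaller compact sets. After doing so, we may assume that the sets $p_i(S)$ are pairwise disjoint and that restriction, in local frames, gives a surjection
\[
H^0(L)\longrightarrow\bigoplus_{i=1}^kC(p_i(S),L)\cong C(S,\bC)^k .
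\]
This map is open by the open mapping theorem.

The set of $h$ such that $s+h$ does not vanish at all the entries of any tuple in $S$ is open, because $S$ is compact. It is dense by Lemma~\ref{lem:dimension} with $r=0$. Baire's theorem finishes the proof.
\end{proof}

\begin{proposition}\label{prop:general}
Let $A'\subset M$ be closed and saturated. Let $s$ and $s'$ be continuous sections of $L$, with $s$ holomorphic on $A'$. One can arrange that they have fewer than $k$ common zeros on every leaf, by adding to each of them an arbitrarily small element of $H^0(L)$ and an arbitrarily small continuous section vanishing on $A'$.
\end{proposition}

\begin{proof}
Choose a finite union of slices meeting every leaf in at least $k$ points, and apply Lemma~\ref{lem:slices} to $s$. We may then assume that $s$ does not vanish identically on any leaf. Its zeros on each leaf of $A'$ are therefore isolated.

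We claim that the zero set $Y$ of $s$ in $A'$ is a countable union of slices. By the argument principle, $Y$ is locally the zero set of a monic polynomial in $z$ whose coefficients are continuous functions on the trace of $A'$ on the transversal. The set of parameters where this polynomial has a given number of distinct roots is locally closed. Over that set, the roots are locally given by continuous functions. The claim follows by second countability.

Apply Lemma~\ref{lem:slices} to $Y$ and $s'$. The conclusion now holds for all leaves in $A'$, and it is unaffected by adding sections which vanish on $A'$.

It remains to treat $k$-tuples of distinct points on a common leaf outside $A'$. Using holonomy maps and small rational squares in the plaques, we can cover these by countably many families of the form
\[
\big\{(\iota_1(z_1,t),\dotsc,\iota_k(z_k,t))\ \big|\ z_i\in[0,1]^2,\ t\in S\big\}.
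\]
Here $S$ is a compact subset of a transversal, and the $\iota_i\colon[0,1]^2\times S\to M\setminus A'$ are embeddings with pairwise disjoint images, each contained in a chart.

Work in the Banach space of pairs of continuous sections vanishing on $A'$. For each family, consider the perturbations after which no tuple of the family consists entirely of common zeros. They form an open set by compactness. This set is dense, by Lemma~\ref{lem:dimension} with $r=2$ applied to the $\bR^4$-valued maps $(s,s')\circ\iota_i$, together with Tietze's theorem. We conclude by Baire's theorem.
\end{proof}

\subsection{The proof of \texorpdfstring{Theorem~\ref{thm:sections}}{Theorem 4.1}}\label{subsec:removal}

\begin{proof}[Proof of Theorem~\ref{thm:sections}]
Let $0\leq i\leq m$, and suppose that $s_0,\dotsc,s_{i-1}$ are already holomorphic on $M$. We show how to make $s_i$ holomorphic as well.

If $i=0$, apply Proposition~\ref{prop:general} to $(s_1,s_2)$ with $A'=A$. If $i>0$, choose an index $q\notin\{0,i\}$, which exists because $m\geq2$, and apply the proposition to $(s_0,s_q)$ with $A'=M$. In both cases all the sections stay holomorphic on $A$, and $s_0,\dotsc,s_{i-1}$ stay holomorphic on $M$. As $M$ is compact and the perturbation is small, the straight line to the perturbed tuple creates no common zero.

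The compact set
\[
Z=\{x\in M\mid s_l(x)=0\text{ for all }l\neq i\}
\]
now meets each leaf in fewer than $k$ points, and $s_i$ has no zero on $Z$. By Proposition~\ref{prop:density}, there is $h\in H^0(L)$ with $|h-s_i|<|s_i|$ on $Z$. The sections $(1-\theta)s_i+\theta h$, for $\theta\in[0,1]$, have no zero on $Z$ and are holomorphic on $A$. Substituting them for $s_i$ gives a homotopy of the required kind, at the end of which the $i$-th section is holomorphic on $M$. The theorem follows by induction on $i$.
\end{proof}

\end{document}
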